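\documentclass[11pt,a4paper]{scrartcl}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Local asymptotic normality of mixing time series and efficient sequential change point tests based on U-statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The quality of a sequential change point test based on $U$-statistics depends on its kernel. We determine how good a kernel can be for a mixing time series of unknown structure, and show that tests of other kinds cannot do better. The argument rests on a general theorem. In any family of stationary processes whose strong mixing coefficients have a bounded sum, almost every parameter is of one of two types: either the family is locally asymptotically normal there, or the parameter can be separated from its neighbours faster than at rate $\sqrt n$ along a subsequence. No smoothness, domination or Markov property is assumed, and the Fisher information is the largest efficacy of a moment condition. This extends a theorem of Le Cam for independent data and covers partially observed Markov chains on general state spaces. For changes in the mean we construct one data-driven kernel which holds the asymptotic level and attains the Fisher information for every non-degenerate absolutely regular series with mixing rate $O(k^{-\nu})$, $\nu>1$. If the information is finite and one observation has a density given the others, monitoring with this kernel matches every location-invariant sequential test under local alternatives, including tests that know the law of the noise.
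\end{abstract}

\section{Introduction}

When observations arrive one at a time, a structural break has to be found while the data are still being collected. Chu, Stinchcombe and White \cite{CSW} treat this as a testing problem, in which a stable historic sample is used to bound the probability of ever raising a false alarm. Kirch and Stoehr \cite{KS} developed such tests for general two-sample $U$-statistics of time series. In their simulations the Wilcoxon kernel loses little against the difference of means for normal data and gains much for heavy tails. This raises two questions. Which kernel should be used? And could a procedure that is not based on $U$-statistics do better?

For independent data, questions of this kind have a classical answer. The likelihood ratios are locally asymptotically normal (LAN), the best statistic is the sum of the scores, and the score can be learned from the data \cite{Stein,Hajek,Stone}. Moreover, Le Cam \cite{LeCam} showed that a Lipschitz condition in the Hellinger distance already gives LAN at almost every parameter. For time series, LAN and adaptation have been established within models whose likelihood can be analyzed, such as ARMA and other location-scale recursions \cite{Kreiss,DKW}. For hidden Markov models the likelihood theory relies on the filter forgetting its initial state \cite{BR,DMR}. The preservation of LAN under loss of information is studied in \cite{LCY}.

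Recent work on monitoring has a different aim. It gives optimal delay rates under weak dependence \cite{BK}, tests for dependent data in metric spaces \cite{BHT}, and sharp delay constants for changes of fixed size in independent data \cite{BhR} or Markov chains \cite{SR}. We are not aware of a LAN theorem, or of a locally efficient test, for time series that are only known to be mixing.

In this paper we give both. The main result is Theorem~\ref{thm.lan}, which extends Le Cam's theorem to strongly mixing processes. Its proof does not factorize the likelihood. Instead, a test based on the whole sample is regarded as one more kernel, so that a bound for all kernels controls the entire experiment. Theorems~\ref{thm.mon} and~\ref{thm.opt} then answer the two questions above.

\subsection{Change point problem and monitoring statistics}

Let $\{Y_i\}_{i\in\Z}$ be a real-valued, strictly stationary time series of unknown law. We observe
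\begin{equation}\label{model}
X_i=Y_i+d_m1_{\{i>m+k^*\}},\qquad i\ge1,
\end{equation}
where $X_1,\dots,X_m$ is the historic sample. The null hypothesis is $d_m=0$. We write $P_{\delta,s}$ for the local alternative
\[
d_m=\delta/\sqrt m,\qquad k^*=\lfloor sm\rfloor,\qquad \delta\in\R,\ s\ge0 .
\]
Put $\bY_i=(\dots,Y_{i-1},Y_i)$ and define $\bX_i$ likewise, with $X_i=0$ for $i\le0$. A function $\psi(\bY_i)$ has \emph{order} $r$ if it depends only on the last $r$ entries. For bounded functions of finite order let
\begin{equation}\label{lrv}
\langle\varphi,\psi\rangle=\sum_{i\in\Z}\Cov\big(\varphi(\bY_0),\psi(\bY_i)\big),\qquad \sigma^2(\psi)=\langle\psi,\psi\rangle .
\end{equation}
We use the $U$-statistics of \cite{KS}, applied to vectors of consecutive observations:
\begin{equation}\label{ustat}
\Gamma_\psi(m,k)=\frac1m\sum_{i=1}^m\sum_{j=m+1}^{m+k}h(\bX_i,\bX_j),\qquad h(x,y)=\psi(y)-\psi(x).
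\end{equation}
The linear part of Hoeffding's decomposition of any antisymmetric kernel has this form. The CUSUM, modified MOSUM and Page-CUSUM schemes are functionals of $\Gamma_\psi(m,\cdot)$.

Let $\cS$ be the set of continuously differentiable functions of finite order that are bounded together with their partial derivatives. Let $D\psi$ be the sum of the partial derivatives and $a(\psi)=\E D\psi(\bY_0)$. A shift by $d$ moves the mean of $\psi$ by about $d\,a(\psi)$, so the efficacy of the kernel is $a(\psi)^2/\sigma^2(\psi)$. We define
\begin{equation}\label{info}
I=\sup\left\{\frac{a(\psi)^2}{\sigma^2(\psi)}:\ \psi\in\cS,\ \sigma(\psi)>0\right\}.
\end{equation}
This is a time series version of Huber's variational definition of the Fisher information \cite{Huber}.

\subsection{Examples}

\subsubsection{Difference-of-means statistic}
Here $\psi$ is the identity and the efficacy is $1/\sigma_D^2$, where $\sigma_D^2>0$ is the long-run variance of $\{Y_i\}$. Suppose that $\E|Y_0|^q<\infty$ and $\sum_k\alpha(k)^{1-2/q}<\infty$ for some $q>2$, where $\alpha(k)$ are the strong mixing coefficients. By dominated convergence, the efficacy of $R\tanh(x/R)$ tends to $1/\sigma_D^2$ as $R\to\infty$. Hence $I\ge1/\sigma_D^2$.

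\subsubsection{Wilcoxon statistic}
The linear part of this kernel is given by the distribution function $F$ of $Y_0$. If $F$ has a bounded continuous density $f$ and $\sigma(F)>0$, then $F\in\cS$ and $I\ge(\int f^2)^2/\sigma^2(F)$.

\subsection{A data-driven kernel}\label{sec.kernel}

Fix functions $f_j\in C_c^\infty(\R^{r_j})$, $j\ge1$, with $r_j\le j$ and $|f_j|,|Df_j|,|D^2f_j|\le1$. Choose them so that, for every $r$, the scalar multiples of those with $r_j=r$ are dense in $C_c^\infty(\R^r)$ in the $C^1$-norm.

Put $J=\lfloor\log m\rfloor$ and $m_0=\lfloor m^{1/3}\rfloor$. For $j\le J$, let $\hat a_j$ be the average of $Df_j(\bX_i)$ over $J\le i\le m_0$. Let $\hat\sigma_j^2$ be the sum of the empirical autocovariances of $f_j(\bX_i)$, $J\le i\le m_0$, over all lags $|l|\le m_0^{1/4}$. Among the $j\le J$ with $\hat\sigma_j^2\ge1/J$, let $\hat\jmath$ be the first maximizer of $|\hat a_j|/\hat\sigma_j$, and set
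\[
\hat\psi=\operatorname{sign}(\hat a_{\hat\jmath})\,f_{\hat\jmath}/\hat\sigma_{\hat\jmath},\qquad
\widehat\Gamma(m,k)=\Gamma_{\hat\psi}(m,k).
\]
If there is no such $j$, put $\hat\psi=0$. The construction uses neither a model nor the mixing rate. Its tuning sequences are chosen to keep the proofs short, and we make no claim about its behaviour in small samples.

\medskip
Section~\ref{sec.lan} contains the general LAN theorem. The limits of $\widehat\Gamma$ under the null hypothesis and under local alternatives are given in Section~\ref{sec.mon}, and its efficiency in Section~\ref{sec.opt}. Section~\ref{sec.reg} discusses the assumptions. All proofs are in the Appendix.

\section{Asymptotics}

For a signed measure we write $\|\mu\|=\sup_{|\varphi|\le1}|\int\varphi\,d\mu|$, so that singular probability measures are at distance $2$. The strong mixing coefficient $\alpha(k)$ is the supremum of $|P(A\cap B)-P(A)P(B)|$ over $A\in\sigma(Y_i:i\le0)$ and $B\in\sigma(Y_i:i\ge k)$. The coefficient of absolute regularity $\beta(k)\ge\alpha(k)$ is half the distance between the joint law of these two parts of the series and the product of their laws.

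\subsection{Local asymptotic normality}\label{sec.lan}

In this section the observations take values in any countably generated measurable space. Fix an increasing sequence of finite partitions that generates its $\sigma$-field. Let $\cD$ be the vector space of \emph{step functions}: functions of finite order that depend on each observation only through its cell in one of these partitions.

Let $\Theta\subset\R^p$ be open and let $\{P_\theta:\theta\in\Theta\}$ be an arbitrary family of stationary laws. Write $P_\theta^n$ for the law of $(Y_1,\dots,Y_n)$. A subscript $\theta$ on other quantities means that they are computed under $P_\theta$. We call $\theta$ \emph{regular} if, for some $L<\infty$,
\begin{equation}\label{regular}
\|P_{\theta'}^n-P_\theta^n\|\le L\sqrt n\,|\theta'-\theta|\qquad\text{for all }n\ge1,\ \theta'\in\Theta .
\end{equation}
Since the left side is at most $2$, it suffices to check this for $\theta'$ near $\theta$. Let $\Lambda_n(h)$ be the logarithm of the density of the absolutely continuous part of $P^n_{\theta+h/\sqrt n}$ with respect to $P^n_\theta$. For $\psi$ of order $r$ put
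\[
\Delta_n(\psi)=\frac1{\sqrt n}\sum_{i=r}^n\big(\psi(\bY_i)-\E_\theta\psi\big).
\]

\begin{theorem}\label{thm.lan}
Suppose that $\sum_k\alpha_\theta(k)<\infty$ for every $\theta\in\Theta$.
\begin{itemize}
\item[a)] The following holds at Lebesgue-almost every regular $\theta$. The gradient $\nabla\E_\theta\psi$ exists for all $\psi\in\cD$, and
\begin{equation}\label{infotheta}
h^\top I_\theta h=\sup_{\psi\in\cD}\frac{(h^\top\nabla\E_\theta\psi)^2}{\sigma_\theta^2(\psi)}\qquad(0/0=0)
\end{equation}
defines a finite positive semidefinite matrix $I_\theta$. There are $\psi_j\in\cD^p$, with long-run covariance matrices tending to $I_\theta$, such that for all $H,\epsilon>0$
\begin{equation}\label{additive}
\lim_{j\to\infty}\limsup_{n\to\infty}\sup_{|h|\le H}
P_\theta\Big(\big|\Lambda_n(h)-h^\top\Delta_n(\psi_j)+\tfrac12h^\top I_\theta h\big|>\epsilon\Big)=0 .
\end{equation}
In particular, the family is LAN at $\theta$: there are statistics $\Delta_n$, converging in distribution to $N(0,I_\theta)$ under $P_\theta$, such that for every bounded sequence $h_n$
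\[
\Lambda_n(h_n)=h_n^\top\Delta_n-\tfrac12h_n^\top I_\theta h_n+o_{P_\theta}(1).
\]
\item[b)] If $\sup_\theta\sum_k\alpha_\theta(k)<\infty$ and $\theta$ is not regular, then there are $n_k\to\infty$ and $\theta_k$ with
\[
\sqrt{n_k}\,|\theta_k-\theta|\to0\qquad\text{and}\qquad\|P^{n_k}_{\theta_k}-P^{n_k}_\theta\|\to2 .
\]
\end{itemize}
\end{theorem}

The conclusion of b) excludes LAN. Under its mixing condition, regularity is therefore necessary and sufficient for LAN, up to a null set of parameters. By \eqref{additive}, sums of bounded functions of finitely many consecutive observations carry all the local information.

The right side of \eqref{infotheta} is the efficiency bound of the generalized method of moments \cite{Hansen}. It is known to agree with the Fisher information when the moments span the score \cite{CF}. In Theorem~\ref{thm.lan} no score is assumed to exist. The Hilbert space generated by \eqref{lrv}, on which the proof is based, is also used in statistical mechanics to describe tangents to curves of states \cite{Doyon}.

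Both mixing and \eqref{regular} are preserved when part of each observation is hidden. This gives the following result, where KL is the Kullback--Leibler divergence.

\begin{corollary}\label{cor.hmm}
Let $\{Z_i\}$ be a stationary Markov chain on a standard Borel space, with transition kernel $K_\theta$ and marginal law $\pi_\theta$. Suppose that for every $\theta$, as $\theta'\to\theta$,
\[
\|\pi_{\theta'}-\pi_\theta\|=O(|\theta'-\theta|),\qquad
\int\mathrm{KL}\big(K_\theta(z,\cdot)\,\|\,K_{\theta'}(z,\cdot)\big)\,\pi_\theta(dz)=O(|\theta'-\theta|^2).
\]
If $f$ is measurable and $Y_i=f(Z_i)$ has summable strong mixing coefficients for every $\theta$, then the model for $\{Y_i\}$ is LAN at almost every $\theta$.
\end{corollary}

No compactness, minorization or stability of the filter is required. The null set cannot be removed, even for finite chains. Let $\xi_i$ be i.i.d.\ signs with mean $\theta\in(-1,1)$ and $Y_i=\xi_{i-1}\xi_i$. Every $\theta$ is regular. The likelihood ratio against $\theta=0$ is
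\[
\tfrac12\prod_{i=0}^n(1+\theta\xi_i)+\tfrac12\prod_{i=0}^n(1-\theta\xi_i).
\]
For $\theta=h/\sqrt n$ it converges in distribution to $e^{-h^2/2}\cosh(hN)$ with $N$ standard normal, so LAN fails at $0$.

In location families there are no exceptional parameters.

\begin{corollary}\label{cor.loc}
Let $\{Y_i\}$ be real-valued and stationary, with $\sum_k\alpha(k)<\infty$ and $\sigma(\psi)>0$ for some $\psi\in\cS$. Let $P_\theta$ be the law of $\{Y_i+\theta\}$. Then $I>0$, and $\theta=0$ is regular if and only if $I<\infty$. In that case the family is LAN at every $\theta$ with information $I$. Moreover, \eqref{additive} holds at $\theta=0$ for any $\psi_j\in\cS$ with $2a(\psi_j)-\sigma^2(\psi_j)\to I$.
\end{corollary}

\subsection{Asymptotics under the null hypothesis and under local alternatives}\label{sec.mon}

We return to model \eqref{model}.

\begin{assumption}\label{ass.mix}
We have $\beta(k)=O(k^{-\nu})$ for some $\nu>1$, and $\sigma(\psi)>0$ for some $\psi\in\cS$.
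\end{assumption}

No moments are required. Let $\widehat U_m$ be the linear interpolation of $\widehat U_m(k/m)=m^{-1/2}\widehat\Gamma(m,k)$, $k\ge0$. For a standard Wiener process $B$ put
\[
U(t)=B(1+t)-(1+t)B(1),\qquad U_{c,s}(t)=U(t)+c\,(t-s)_+ .
\]
For $0\le\gamma<1/2$, let $C_\gamma$ be the separable Banach space of continuous functions $x$ on $[0,\infty)$ such that $x(t)/t^\gamma\to0$ as $t\to0$ and $x(t)/t$ converges as $t\to\infty$. Its norm is $\sup_{t>0}|x(t)|/\max(t^\gamma,t)$.

\begin{theorem}\label{thm.mon}
Let Assumption~\ref{ass.mix} hold, let $0\le\gamma<1/2$ and $m\to\infty$.
\begin{itemize}
\item[(i)] Under the null hypothesis, $\widehat U_m$ converges in distribution to $U$ in $C_\gamma$.
\item[(ii)] If $I<\infty$, then under $P_{\delta,s}$ it converges in distribution to $U_{\delta\sqrt I,s}$ in $C_\gamma$.
\item[(iii)] If $I=\infty$ and $\delta\ne0$, then $|\widehat U_m(t)|\to\infty$ in $P_{\delta,s}$-probability for every $t>s$.
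\end{itemize}
\end{theorem}

The weighted suprema of the three monitoring schemes in \cite{KS} are continuous functionals on $C_\gamma$. Hence the critical values from Theorem~1 there, with unit variances, apply to $\widehat\Gamma$ over an infinite horizon. By (ii), each scheme then operates with efficacy $I$, which is at least that of every fixed kernel in $\cS$.

\subsection{Efficiency}\label{sec.opt}

We now compare $\widehat\Gamma$ with arbitrary procedures. A stopping time $\tau_m$, for which $\{\tau_m\le k\}$ is determined by $X_1,\dots,X_{m+k}$, is \emph{location-invariant} if it is unchanged when a constant is added to all observations. This expresses that the level before the change is unknown. Apart from this, $\tau_m$ may use the law of $\{Y_i\}$ in any way.

Fix inspection times $0<t_1<\dots<t_K$. Let $A_l:C[0,t_l]\to[0,1]$ be continuous functionals, nondecreasing in $l$ along every path, and let $V$ be an independent uniform random variable. The associated \emph{$U$-statistic rule} $\hat\tau_m$ stops at the first time $\lfloor t_lm\rfloor$ with $A_l(\widehat U_m)>V$, where the path is held constant after $\lfloor t_lm\rfloor/m$. If there is no such time, it never stops.

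\begin{assumption}\label{ass.ac}
The conditional law of $Y_0$ given $\{Y_i:i\ne0\}$ is almost surely absolutely continuous.
\end{assumption}

\begin{theorem}\label{thm.opt}
Let Assumptions~\ref{ass.mix} and~\ref{ass.ac} hold and $I<\infty$. Let $\tau_m$ be location-invariant stopping times with $\limsup_mP_{H_0}(\tau_m<\infty)\le\alpha$ for this law of $\{Y_i\}$. Fix $t_1<\dots<t_K$ and $\epsilon,\delta_0>0$. Then for every subsequence there are a further subsequence and a $U$-statistic rule $\hat\tau_m$ such that, along it,
\[
\limsup_m\big|P_{\delta,s}(\hat\tau_m\le t_lm)-P_{\delta,s}(\tau_m\le t_lm)\big|\le\epsilon
\qquad\text{for all } l\le K,\ |\delta|\le\delta_0,\ s\ge0 .
\]
The rule $\hat\tau_m$ has asymptotic level at most $\alpha$ under every law satisfying Assumption~\ref{ass.mix}.
\end{theorem}

Thus one rule reproduces the power and the distribution of the alarm time of the competitor, for all sizes and times of the change simultaneously. Knowing the law of the noise up to location gives no asymptotic advantage.

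\begin{corollary}\label{cor.env}
In the situation of Theorem~\ref{thm.opt}, for $t>s$ and with $\Phi$ the standard normal distribution function,
\[
\limsup_m P_{\delta,s}(\tau_m\le tm)\le\Phi\left(|\delta|\sqrt{\frac{I\,(t-s)(1+s)}{1+t}}-\Phi^{-1}(1-\alpha)\right).
\]
The bound is attained by the one-sided test based on $\widehat U_m(t)/(1+t)-\widehat U_m(s)/(1+s)$.
\end{corollary}

These results hold for each fixed law of the noise. They concern changes of order $m^{-1/2}$ at times of order $m$, and assert no optimality for changes of fixed size or for $k^*/m\to\infty$.

\subsection{Regularity assumptions}\label{sec.reg}

We require the series itself to be mixing, whereas \cite{KS} also allow approximating functionals of mixing processes. The other conditions of Theorem~\ref{thm.opt} can be checked without computing a likelihood. The next lemma covers stochastic volatility, regime switching and arbitrary signals observed with noise.

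\begin{lemma}\label{lem.ex}
Let $Y_i=M_i+W_i\varepsilon_i$ satisfy Assumption~\ref{ass.mix}. Here $\{(M_i,W_i)\}$ is stationary with $W_i>0$ and $\E W_0^{-2}<\infty$. The $\varepsilon_i$ are i.i.d., independent of this process, and have finite Fisher information $I_\varepsilon$ for location. Then Assumption~\ref{ass.ac} holds and $I<\infty$.
\end{lemma}

Assumption~\ref{ass.ac} cannot be dropped from Theorem~\ref{thm.opt}. Let $Y_i=\varepsilon_i+\varepsilon_{i-1}$ with i.i.d.\ standard normal $\varepsilon_i$. By Gaussian integration by parts, $a(\psi)$ is the long-run covariance of $\psi(\bY_i)$ and $\varepsilon_i/2$. Hence $I\le1/4$, and the difference of means gives equality. If $m+k^*$ is odd, however, the location-invariant statistics
\[
\sum_{i=1}^{2k}(-1)^iX_i=\varepsilon_{2k}-\varepsilon_0+d_m1_{\{2k>m+k^*\}},\qquad k\ge1,
\]
form a Gaussian mean change model with information $1/2$ per original observation. For even $m+k^*$ the same holds when the sums run from $2$ to $2k+1$, up to sign. So the bound of Corollary~\ref{cor.env} fails.

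\appendix
\section{Proofs}

We begin with the estimate that allows a function of the whole sample to be treated as a kernel.

\begin{lemma}\label{lem.cov}
Let $\bar\alpha=\sum_{k\ge1}\alpha(k)<\infty$. Let $\varphi=\varphi(Y_1,\dots,Y_n)$ with $|\varphi|\le1$, and let $\psi$ be bounded of order $r\le n$. Then
\[
\sigma^2(\varphi)\le(2+8\bar\alpha)\,n,\qquad
\Big|\langle\varphi,\psi\rangle-\Cov\Big(\varphi,\sum_{i=r}^n\psi(\bY_i)\Big)\Big|\le(2r+8\bar\alpha)\|\psi\|_\infty .
\]
\end{lemma}

\begin{proof}
Two variables bounded by one, whose time ranges are at distance $k\ge1$, have covariance at most $4\alpha(k)$ in absolute value \cite[Theorem 17.2.1]{IL}. In the series for $\sigma^2(\varphi)$, fewer than $2n$ terms have overlapping ranges. In $\langle\varphi,\psi\rangle=\sum_{i\in\Z}\Cov(\varphi,\psi(\bY_i))$, fewer than $2r$ terms with $i\notin[r,n]$ have overlapping ranges. In both cases each distance $k$ occurs twice among the other terms.
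\end{proof}

\subsection{Proofs of Section \ref{sec.lan}}

\begin{proof}[Proof of Theorem \ref{thm.lan} a)]
\emph{Step 1: choice of the parameter.}
For an integer $L$, let $\Theta_L$ be the set of $\theta$ satisfying \eqref{regular}. By the triangle inequality it is closed in $\Theta$. Call a product of finitely many cells a cylinder. There are countably many cylinders, and $\E_\theta\psi$ is a finite linear combination of cylinder probabilities for each $\psi\in\cD$.

These probabilities are Lipschitz on $\Theta_L$. By Stepanov's theorem \cite[3.1.9]{Federer}, as functions on $\Theta$ they are differentiable at almost every point of $\Theta_L$. Their gradients agree almost everywhere on $\Theta_L$ with those of Lipschitz extensions, and so are measurable. Each $\alpha_\theta(k)$ is a countable supremum of continuous functions on $\Theta_L$.

By Egorov's theorem and the density theorem, $\Theta_L$ is therefore, up to a null set, a countable union of measurable sets $A$ with the following properties:
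\begin{itemize}
\item $\sum_k\alpha_\theta(k)$ converges uniformly on $A$;
\item all cylinder probabilities are differentiable at each point of $A$;
\item each point of $A$ is a density point of $A$.
\end{itemize}
Fix such an $A$. By uniform convergence, $\sigma_\theta^2(\psi)$ is continuous on $A$ for each $\psi\in\cD$, and the variance of $\Delta_n(\psi)$ under $P_\theta$ tends to it uniformly on $A$.

\emph{Step 2: the information is finite.}
Let $\theta\in A$, $\psi\in\cD$ and $|h|=1/(2L)$. Choose $\theta_n\in A$ with $\sqrt n(\theta_n-\theta)\to h$. The statistic $\Delta_n(\psi)$, centered at $\theta$, has limiting variance $\sigma_\theta^2(\psi)$ under both $P_\theta$ and $P_{\theta_n}$. Its limiting means are $0$ and $b=h^\top\nabla\E_\theta\psi$.

Suppose that $|b|>4\sigma_\theta(\psi)$. By Chebyshev's inequality, the test with threshold $b/2$ eventually has both error probabilities below $1/4$. Then $\|P^n_{\theta_n}-P^n_\theta\|\ge1$, whereas \eqref{regular} bounds this norm by $1/2+o(1)$. Hence
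\[
|\nabla\E_\theta\psi|\le8L\,\sigma_\theta(\psi)\qquad\text{for all }\psi\in\cD,\ \theta\in A.
\]
Let $\mathcal H_\theta$ be the Hilbert space obtained from $(\cD,\langle\cdot,\cdot\rangle_\theta)$ by factoring out null vectors and completing. By the Riesz theorem there are $s_\theta^1,\dots,s_\theta^p\in\mathcal H_\theta$, of norm at most $8L$, with
\begin{equation}\label{riesz}
\partial_u\E_\theta\varphi=\langle\varphi,s_\theta^u\rangle_\theta\qquad\text{for all }\varphi\in\cD,\ 1\le u\le p.
\end{equation}
Their Gram matrix $I_\theta$ satisfies \eqref{infotheta}. It is measurable on $A$, since $h^\top I_\theta h$ is the supremum of $2h^\top\nabla\E_\theta\psi-\sigma^2_\theta(\psi)$ over the countably many rational-valued $\psi\in\cD$.

\emph{Step 3: the score of the whole sample.}
For $\psi=(\psi^1,\dots,\psi^p)\in\cD^p$ define $e_\theta(\psi)\ge0$ by
\[
e_\theta(\psi)^2=\sum_u\|s_\theta^u-\psi^u\|^2_{\mathcal H_\theta}
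=\operatorname{tr}I_\theta-2\sum_u\partial_u\E_\theta\psi^u+\sum_u\sigma_\theta^2(\psi^u).
\]
Identity \eqref{riesz} holds for functions of every order, in particular for a step function $\varphi$ of $Y_1,\dots,Y_n$ with $|\varphi|\le1$. Replace $s_\theta^u$ by $\psi^u$ and use the Cauchy--Schwarz inequality and both parts of Lemma~\ref{lem.cov}. This gives
\begin{equation}\label{score}
\big|n^{-1/2}\nabla\E_\theta\varphi-\Cov_\theta\big(\varphi,\Delta_n(\psi)\big)\big|\le C\,e_\theta(\psi)+C_\psi n^{-1/2},
\end{equation}
uniformly in $\theta\in A$ and in $\varphi$. The constant $C$ does not depend on $\psi$.

Almost every $\theta_0\in A$ is a point of approximate continuity, relative to $A$, of $I_\theta$ and of the gradients of all cylinder probabilities. At such a point $\theta\mapsto e_\theta(\psi)$ is approximately continuous for every $\psi\in\cD^p$. We prove the theorem at $\theta_0$ and write $I_0=I_{\theta_0}$.

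\emph{Step 4: integration.}
Fix $H,R>0$ and $0<\eta\le1$, and take $\psi$ with $e_{\theta_0}(\psi)<\eta$. Below, constants $C$ may depend on $H,R,L,p$ and $A$, but not on $\eta,\psi$ or $n$. Put $\Delta=\Delta_n(\psi)$, centered at $\theta_0$, and let $\E_h$ denote expectation under $P_{\theta_0+h/\sqrt n}$. Let $w$ be smooth with $1_{\{|x|\le R\}}\le w(x)\le1_{\{|x|\le R+1\}}$. For arbitrary step functions $\varphi_n$ of $Y_1,\dots,Y_n$ with $|\varphi_n|\le1$, define on the ball $|h|\le H$
\[
\varphi_{n,h}=\varphi_n\,w(\Delta)\exp\big(-h^\top\Delta+\tfrac12h^\top I_0h\big),\qquad g_n(h)=\E_h\varphi_{n,h}.
\]
Each $\varphi_{n,h}$ is a step function. It is bounded by $C$ and $C$-Lipschitz in $h$.

Let $G_n$ be the set of $h$ in the ball such that $\theta=\theta_0+h/\sqrt n$ lies in $A$ and $e_\theta(\psi)<\eta$. By the choice of $\theta_0$, the measure of the rest of the ball tends to zero. By \eqref{regular},
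\begin{equation}\label{lip}
|g_n(h')-g_n(h)|\le C|h'-h|\qquad\text{for }h\in G_n,\ |h'|\le H.
\end{equation}
At $h\in G_n$ the function $g_n$ is differentiable. The product rule and \eqref{score} give
\[
\nabla g_n(h)=\Cov_h(\varphi_{n,h},\Delta)-\E_h\big[\varphi_{n,h}(\Delta-I_0h)\big]+\rho_n(h)
=g_n(h)\,(I_0h-\E_h\Delta)+\rho_n(h),
\]
where $|\rho_n(h)|\le C\eta+o(1)$ uniformly on $G_n$. Uniformly in the ball, the $u$-th coordinate of $\E_h\Delta$ tends to $\sum_vh_v\langle\psi^u,s^v_{\theta_0}\rangle_{\theta_0}$. This differs from $(I_0h)_u$ by at most $C\eta$. Hence $|\nabla g_n|\le C\eta$ on $G_n$ for large $n$.

Extend $g_n|_{G_n}$ to a $C$-Lipschitz function $\tilde g_n$ on the ball. The sets $G_n$ become dense, so \eqref{lip} gives $\sup|\tilde g_n-g_n|\to0$. Moreover $\nabla\tilde g_n=\nabla g_n$ almost everywhere on $G_n$. Every uniform limit point of the $\tilde g_n$ therefore has a weak gradient bounded by $C\eta$. By the Arzel\`a--Ascoli theorem,
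\[
\limsup_n\sup_{|h|\le H}|g_n(h)-g_n(0)|\le C\eta .
\]
The sequence $\varphi_n$ was arbitrary, and step functions determine the total variation norm. Multiplying by the exponential factor, which is bounded where $w(\Delta)\neq0$, we obtain
\[
\limsup_n\sup_{|h|\le H}\Big\|w(\Delta)\Big(P^n_{\theta_0+h/\sqrt n}-e^{h^\top\Delta-\frac12h^\top I_0h}P^n_{\theta_0}\Big)\Big\|\le C\eta .
\]

\emph{Step 5: conclusion.}
The last norm bounds the $P_{\theta_0}$-expectation of $|e^{\Lambda_n(h)}-e^{h^\top\Delta-h^\top I_0h/2}|$ on $\{|\Delta|\le R\}$. On this event the second exponential is bounded away from zero. Also $\lim_n\E_{\theta_0}|\Delta|^2\le p(8L+1)^2$. Thus the upper limit in \eqref{additive}, with $\psi$ in place of $\psi_j$, is at most
\[
C_\epsilon\,\eta+p(8L+1)^2R^{-2}.
\]
Let $\eta\to0$ and then $R\to\infty$. This proves \eqref{additive} for any $\psi_j$ with $e_{\theta_0}(\psi_j)\to0$. Their long-run covariance matrices tend to $I_0$. For fixed $j$, $\Delta_n(\psi_j)$ is asymptotically normal by \cite[Theorem 18.5.4]{IL}. LAN follows with $\Delta_n=\Delta_n(\psi_{j(n)})$ if $j(n)\to\infty$ slowly enough.
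\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.lan} b)]
For each $k$ there are $\theta_k$, $r_k$ and a function $\varphi_k$ of order $r_k$ with $|\varphi_k|\le1$ and
\[
2\ge b_k:=|\E_{\theta_k}\varphi_k-\E_\theta\varphi_k|>k\sqrt{r_k}\,|\theta_k-\theta| .
\]
Put $N_k=\lceil k/b_k^2\rceil$ and $n_k=N_kr_k\ge k/4$. The average of $\varphi_k$ over $N_k$ consecutive disjoint blocks has variance at most $C/N_k\le Cb_k^2/k$ under both laws, and its two means differ by $b_k$. Chebyshev's inequality gives $\|P^{n_k}_{\theta_k}-P^{n_k}_\theta\|\to2$. Finally,
$n_k|\theta_k-\theta|^2\le N_kb_k^2/k^2\le(k+4)/k^2\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.hmm}]
Compare both chains with the chain that has initial law $\pi_\theta$ and kernel $K_{\theta'}$. The chain rule for KL and Pinsker's inequality show that the laws of $(Z_1,\dots,Z_n)$ are at distance $O(\sqrt n|\theta'-\theta|)$, uniformly in $n$. Applying $f$ does not increase this distance. So every $\theta$ is regular.
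\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.loc}]
If $\sigma(\psi)=0$ and $a(\psi)\ne0$, adding a small multiple of a function with positive long-run variance shows that $I=\infty$. As $a(\arctan)>0$, we get $I>0$ in every case. If $I<\infty$, we also get $|a(\psi)|\le\sqrt I\sigma(\psi)$ for all $\psi\in\cS$.

The space $\cS$ is closed under products, translations and composition with smooth functions, and it determines the total variation norm. For $\psi\in\cS$, the functions
\[
\tfrac{d}{d\theta}\E_\theta\psi=a(\psi(\cdot+\theta))\qquad\text{and}\qquad\sigma_\theta^2(\psi)=\sigma^2(\psi(\cdot+\theta))
\]
are continuous in $\theta$ by dominated convergence. If $0$ is regular, Step~2 with $\cS$ in place of $\cD$ gives $I<\infty$.

Conversely, let $I<\infty$. By Lemma~\ref{lem.cov}, $|\frac d{d\theta}\E_\theta\varphi|\le C\sqrt n$ for all $\varphi\in\cS$ of order $n$ with $|\varphi|\le1$. So every $\theta$ is regular, with the same $L$. By translation invariance, the supremum in \eqref{infotheta} over $\cS$ gives $I_\theta=I$ for all $\theta$. Hence $e_\theta(\psi)$ is continuous, and $e_0(\psi)^2=I-2a(\psi)+\sigma^2(\psi)$. Steps 3--5 now apply with $\cS$ in place of $\cD$, with $A=\R$ and at every $\theta_0$.
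\end{proof}

\subsection{Proofs of Section \ref{sec.mon}}

We need an invariance principle for kernels that change slowly with $m$.

\begin{lemma}\label{lem.ip}
Let Assumption~\ref{ass.mix} hold. Let $\psi_m$ have order at most $\log m$ and satisfy $|\psi_m|\le\log m$. Put $S_k=\sum_{i=1}^k(\psi_m(\bY_i)-\E\psi_m)$. For $0\le\gamma<1/2$ and any $N=N_m\ge1$,
\begin{equation}\label{hr}
\max_{k\le N}\frac{|S_k|}{k^\gamma}=O_P(N^{1/2-\gamma}\log^2m),\qquad
\sup_{k\ge N}\frac{|S_k|}{k}=O_P(N^{-1/2}\log^2m).
\end{equation}
If $\sigma(\psi_m)\to\sigma$, then there are $c>0$, numbers $\sigma_m\to\sigma$ and, on an enlarged probability space, Wiener processes $W_m$ with
\begin{equation}\label{ip}
\max_{k\le m^{1+c}}|S_k-\sigma_mW_m(k)|=O_P(m^{1/2-c}).
\end{equation}
\end{lemma}

\begin{proof}
Take $2<q<2\nu$ and write $\xi_i$ for the summands. By \cite[Proposition 4]{DD},
\[
\|S_N\|_q^2\le2qN\|\xi_0\|_\infty\sum_{k\ge0}\big\|\E(\xi_k\mid\xi_i,\,i\le0)\big\|_{q/2}.
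\]
If $\psi_m$ has order $r$, the term with index $k\ge r$ is at most $\|\xi_0\|_\infty(4\alpha(k-r+1))^{2/q}$, which is summable. Thus $\|S_N\|_q\le C\sqrt N\log^2m$. Since $q>2$, the same bound holds for $\max_{k\le N}|S_k|$ by \cite[Theorem 1]{Moricz}. Summing over dyadic ranges of $k$ gives \eqref{hr}.

Split $[1,m^{1+c}]$, with $c<1/4$, into alternating blocks of lengths $\lfloor m^{3/4}\rfloor$ and $\lfloor m^{1/2}\rfloor$. There are $O(m^{1/4+c})$ blocks. By Berbee's coupling \cite{Berbee}, the sums over the long blocks coincide with i.i.d.\ variables $\zeta_b$ outside an event of probability $O(m^{1/4+c-\nu/2})=o(1)$. The same is true of the short blocks. By Kolmogorov's inequality, the short blocks contribute $O_P(m^{3/8+c/2}\log^2m)$. Incomplete blocks contribute
\begin{equation}\label{blockerr}
O_P\big(m^{3/8+(1/4+c)/q}\log^2m\big).
\end{equation}
By Sakhanenko's theorem \cite{Sakh}, there are independent centered normal variables $\zeta_b'$ with the same variances such that
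\[
\E\max_l\Big|\sum_{b\le l}(\zeta_b-\zeta_b')\Big|^q\le C_q\sum_b\E|\zeta_b|^q .
\]
This error is again of order \eqref{blockerr}. Let $\sigma_m^2$ be the variance of $\zeta_1$ divided by the length of a pair of blocks. The covariance inequality shows that $\sigma_m^2-\sigma^2(\psi_m)$ is polynomially small in $m$. Embed the normal variables as increments of $\sigma_mW_m$. The largest oscillation of $W_m$ over a pair of blocks is $O_P(m^{3/8}\log m)$. As $1/(4q)<1/8$, all errors are $O_P(m^{1/2-c})$ for small $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.mon}]
\emph{The selected kernel.}
Each empirical autocovariance in Section~\ref{sec.kernel} is built from averages of bounded functions of order $O(m_0^{1/4})$. Its $L^1$-error is therefore $O(m_0^{-3/8})$. The omitted lags contribute $O(m_0^{(1-\nu)/4})$. The averages $\hat a_j$ are treated in the same way. Hence, for some $c'>0$,
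\[
\max_{j\le J}\big(|\hat a_j-a(f_j)|+|\hat\sigma_j^2-\sigma^2(f_j)|\big)=O_P(m^{-c'}).
\]
Uniformly over the $j$ with $\hat\sigma_j^2\ge1/J$, it follows that $\sigma(f_j)/\hat\sigma_j\to1$ and $\hat a_j/\hat\sigma_j-a(f_j)/\sigma(f_j)\to0$ in probability. Every fixed $j$ with $\sigma(f_j)>0$ is among these indices with probability tending to one.

Any $\psi\in\cS$ is a bounded pointwise limit of $C_c^\infty$ functions of the same order, together with its derivatives. Both $a$ and $\sigma^2$ converge along such a sequence. So the supremum in \eqref{info} can be taken over the $f_j$. We conclude that, in probability,
\begin{equation}\label{selected}
\sigma(\hat\psi)\to1,\qquad a(\hat\psi)\to\sqrt I\in(0,\infty].
\end{equation}
Also, $\hat\psi$ has order at most $J$, and $|\hat\psi|,|D\hat\psi|,|D^2\hat\psi|\le\sqrt J$.

Altering the first $2m_0+J$ terms of the historic sum within these bounds changes $\widehat U_m$ by $O(m^{-1/6}\sqrt J)$ in $C_\gamma$. The other terms depend only on $\hat\psi$ and $\{Y_i:i>2m_0\}$, whose joint law is within $2\beta(m_0)$ of the product law. It therefore suffices to prove the theorem for an arbitrary deterministic sequence $\psi_m$ that satisfies \eqref{selected} and the above bounds.

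\emph{The null hypothesis.}
Up to the negligible initial terms,
\[
\Gamma_{\psi_m}(m,k)=S_{m+k}-S_m-\frac kmS_m .
\]
We compare $\widehat U_m$ with $\sigma_mm^{-1/2}\big(W_m(m+mt)-W_m(m)-tW_m(m)\big)$, which has the law of $\sigma_mU$. By \eqref{ip}, the terms linear in $t$ differ by $o_P(1)$ in $C_\gamma$. For the monitoring sums on $m^{-c}\le t\le m^c/2$, \eqref{ip} gives a weighted difference $O_P(m^{-c(1-\gamma)})$. For smaller and larger $t$, stationarity and \eqref{hr} bound the weighted monitoring sums by
\[
O_P(m^{-c(1/2-\gamma)}\log^2m)\qquad\text{and}\qquad O_P(m^{-c/2}\log^2m).
\]
The same bounds hold for the Wiener process. This proves (i).

\emph{Local alternatives.}
At most $J$ vectors straddle the change. They contribute $O(J^{3/2}m^{\gamma-1/2})=o(1)$ in $C_\gamma$. For the later ones,
\[
\psi_m(\bX_i)=\psi_m(\bY_i)+d_ma(\psi_m)+d_m\big(D\psi_m(\bY_i)-a(\psi_m)\big)+O(d_m^2\sqrt J).
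\]
By \eqref{hr} for $D\psi_m$ with $N=m$, the third term contributes $O_P(|d_m|\log^2m)$. The last term contributes $O(\sqrt{mJ}\,d_m^2)$. Hence $\widehat U_m$ equals its version under the null hypothesis plus $\delta\,a(\psi_m)(t-s)_+$, up to $o_P(1)$ in $C_\gamma$. Now \eqref{selected} gives (ii) and (iii).
\end{proof}

\subsection{Proofs of Section \ref{sec.opt}}

Let the assumptions of Theorem~\ref{thm.opt} hold. Choose smooth compactly supported $\psi_j$ with $2a(\psi_j)-\sigma^2(\psi_j)\to I$. They converge to the Riesz representer of $a$. Hence they form a Cauchy sequence for $\sigma$, and $a(\psi_j)$ and $\sigma^2(\psi_j)$ tend to $I$. Put
\[
B_{m,j}(u)=\frac1{\sqrt{Im}}\sum_{i\le um}\big(\psi_j(\bX_i)-\E\psi_j(\bY_0)\big),\qquad B_m=B_{m,j(m)} .
\]
If $j(m)\to\infty$ slowly enough, the following hold under the null hypothesis.
\begin{itemize}
\item[(B1)] $B_m$ converges in distribution to $B$, locally uniformly. For each $u$, the process $B_m(u+\cdot)-B_m(u)$ is asymptotically independent of $X_1,\dots,X_{\lfloor um\rfloor}$.
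\item[(B2)] Adding $\mu/\sqrt m$ to all observations changes $B_m(u)$ by $\mu\sqrt I\,u+o_P(1)$, locally uniformly in $u$.
\item[(B3)] Consider only the observations between $u_1m+O(1)$ and $u_2m+O(1)$. The log-likelihood ratio for shifting them all by $\mu/\sqrt m$ is
\[
\mu\sqrt I\,\big(B_m(u_2)-B_m(u_1)\big)-\tfrac12\mu^2I(u_2-u_1)+o_P(1).
\]
\end{itemize}
Indeed, by Lemma~\ref{lem.ip}, $B_{m,j}$ and $B_{m,j}-B_{m,j'}$ converge to Wiener processes with variances $\sigma^2(\psi_j)/I$ and $\sigma^2(\psi_j-\psi_{j'})/I$. For slowly growing $j(m)$, the process $B_m$ therefore converges to $B$, and $B_m-B_{m,j}$ tends to zero in probability as $m\to\infty$ and then $j\to\infty$. The independence in (B1) follows from mixing, after dropping a bounded number of terms of $B_{m,j}$. Property (B2) follows for fixed $j$, with $a(\psi_j)/\sqrt I$ in place of $\sqrt I$ and uniformly in bounded $\mu$, from Taylor's formula and the ergodic theorem, and then for slowly growing $j(m)$. Property (B3) follows from Corollary~\ref{cor.loc} and stationarity.

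The next lemma shows that the junction of the two regimes carries no further information.

\begin{lemma}\label{lem.junction}
Let $t>s$, and let $P$ and $Q$ be the laws of $X_1,\dots,X_{m+\lfloor tm\rfloor}$ under the null hypothesis and under $P_{\delta,s}$. Put
\[
L_m=\exp\Big(\delta\sqrt I\,\big(B_m(1+t)-B_m(1+s)\big)-\tfrac12\delta^2I(t-s)\Big).
\]
Then $\lim_{R\to\infty}\limsup_m\|Q-\min(L_m,R)P\|=0$.
\end{lemma}

\begin{proof}
By stationarity we may relabel time so that the change occurs after time $0$. Fix $R$ and an integer $g$. Call the coordinates $1,\dots,g$ inner and all others outer. Let $P^o$ and $Q^o$ be the laws of the observed outer coordinates.

\emph{The outer coordinates.}
Let $\tilde L$ be the minimum of $R$ and the likelihood ratio of the observations after time $g$. By (B3), $\tilde L-\min(L_m,R)\to0$ in $L^1(P)$. By (B1), $\E_P\tilde L\to1-\epsilon_R$, where $\epsilon_R$ does not depend on $g$ and tends to zero as $R\to\infty$. On the coordinates after $g$, the distance between $Q$ and $\tilde LP$ equals $1-\E_P\tilde L$. On the coordinates up to $0$, $P$ and $Q$ agree. Under both laws these two groups are within $2\beta(g)$ of being independent. Hence
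\begin{equation}\label{outer}
\|Q^o-\tilde LP^o\|\le\epsilon_R+2(1+R)\beta(g)+o(1).
\end{equation}

\emph{The inner coordinates.}
By Assumption~\ref{ass.ac}, the law of the two-sided series is continuous in total variation under translations of one coordinate, and hence under translations of the inner vector. It is therefore the total variation limit of the laws obtained by adding a small independent normal vector to the inner coordinates. So it has a density $p(x,y)$ with respect to the product of Lebesgue measure $dx$ on $\R^g$ and the law of all outer coordinates $y$.

Given $\eta>0$, approximate $p$ in $L^1$ to within $\eta/2$ by a finite sum $q$ of products. Each product consists of a continuous compactly supported function of $x$ and a bounded Lipschitz function of finitely many entries of $y$. Dividing by $\max(1,\int|q(x,y)|\,dx)$ preserves this form and at most doubles the error. We may thus assume $\int|q(x,y)|\,dx\le1$ for all $y$, with error at most $\eta$.

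The map $T\mu=q(x,y)\,dx\,\mu(dy)$ is then a contraction in total variation. For large $m$ all coordinates used by $q$ are observed, so
\[
\|P-TP^o\|\le\eta,\qquad\|\tilde LP-T(\tilde LP^o)\|\le R\eta .
\]
In the first inequality, add $d_m$ to all coordinates after time $0$. This turns $P$ into $Q$, $P^o$ into $Q^o$, and $q$ into a translate $q_m$ with $\sup_y\int|q_m-q|\,dx\to0$. Hence $\|Q-TQ^o\|\le\eta+o(1)$. Together with \eqref{outer},
\[
\limsup_m\|Q-\min(L_m,R)P\|\le\epsilon_R+(1+R)\big(2\beta(g)+\eta\big).
\]
Let $\eta\to0$, then $g\to\infty$, and then $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.opt}]
Put $Z_{m,l}=1_{\{\tau_m\le t_lm\}}$. Pass to a subsequence along which $(B_m,Z_{m,1},\dots,Z_{m,K})$ converges under the null hypothesis to $(B,Z_1,\dots,Z_K)$. Let
\[
A_l^*=\E\big(Z_l\mid B(u),\ 1\le u\le1+t_K\big).
\]
Then $0\le A_1^*\le\dots\le A_K^*\le1$ and $\E A_K^*\le\alpha$. By (B1), $A_l^*$ depends only on $B$ on $[1,1+t_l]$, or equivalently on $U|_{[0,t_l]}$ and $B(1+t_l)$.

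Now add $\mu/\sqrt m$ to all observations. This leaves $Z_{m,l}$ unchanged. By (B2), it changes $B_m(1+t)-(1+t)B_m(1)$ by $o_P(1)$. Property (B3) and Le Cam's third lemma therefore give, for all $\mu$ and all bounded continuous $F$,
\[
\E\Big[F\big(Z_l,U|_{[0,t_l]}\big)\exp\Big(\mu\sqrt IB(1+t_l)-\tfrac12\mu^2I(1+t_l)\Big)\Big]=\E F\big(Z_l,U|_{[0,t_l]}\big).
\]
By uniqueness of Laplace transforms, $B(1+t_l)$ is independent of $(Z_l,U|_{[0,t_l]})$. So $A_l^*=A_l^*(U)$ is a functional of $U|_{[0,t_l]}$ alone.

Let $L_l$ be the limit of $L_m$ for $t=t_l$ if $s<t_l$, and $L_l=1$ otherwise. Lemma~\ref{lem.junction} and the Cameron--Martin theorem give
\begin{equation}\label{repr}
P_{\delta,s}(\tau_m\le t_lm)\to\E(Z_lL_l)=\E\big(A_l^*(U)L_l\big)=\E A_l^*\big(U_{\delta\sqrt I,s}\big).
\end{equation}
Approximate each $A_l^*(U)$ in $L^1$ by a continuous functional of $U|_{[0,t_l]}$ with values in $[0,1]$. Take running maxima in $l$. If necessary, multiply all functionals by a common factor less than one so that the last has expectation $\E A_K^*$. For any $\eta>0$ this yields continuous functionals $A_1\le\dots\le A_K$ with
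\[
\E|A_l(U)-A_l^*(U)|\le\eta,\qquad\E A_K(U)\le\alpha .
\]
Let $\hat\tau_m$ be the associated rule. By Theorem~\ref{thm.mon}, $P_{\delta,s}(\hat\tau_m\le t_lm)\to\E(A_l(U)L_l)$. By the Cauchy--Schwarz inequality, this limit differs from \eqref{repr} by at most $(\eta\exp(\delta_0^2It_K))^{1/2}$, which is below $\epsilon$ for small $\eta$. By Theorem~\ref{thm.mon}~(i), the probability of a false alarm tends to $\E A_K(U)\le\alpha$ under every law satisfying Assumption~\ref{ass.mix}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.env}]
Apply \eqref{repr} with $K=1$ and $t_1=t$, along a subsequence that attains the upper limit. We have
\[
B(1+t)-B(1+s)=G+\frac{t-s}{1+t}B(1+t),\qquad G=(1+s)\Big(\frac{U(t)}{1+t}-\frac{U(s)}{1+s}\Big).
\]
The variable $G$ has variance $v=(t-s)(1+s)/(1+t)$, and $B(1+t)$ is independent of $U|_{[0,t]}$. So the limit in \eqref{repr} equals $\E[A_1^*(U)\exp(\delta\sqrt IG-\delta^2Iv/2)]$. The Neyman--Pearson lemma gives the bound, with equality for the one-sided test based on $G$. Theorem~\ref{thm.mon} shows that the test based on $\widehat U_m$ has the same limiting level and power.
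\end{proof}

\subsection{Proofs of Section \ref{sec.reg}}

\begin{proof}[Proof of Lemma \ref{lem.ex}]
Given $\{(M_i,W_i)\}$ and $\{\varepsilon_i:i\ne0\}$, the variable $Y_0$ has a density. It then also has one given the smaller $\sigma$-field generated by $\{Y_i:i\ne0\}$.

Given $\{(M_i,W_i)\}$, the location model for $Y_1,\dots,Y_n$ has Fisher information $I_\varepsilon\sum_{i\le n}W_i^{-2}$. The $L^1$-norm of the derivative of a density is at most the square root of the Fisher information. Integrating in $\theta$ and using Jensen's inequality gives
\[
\|P^n_\theta-P^n_0\|\le|\theta|\,\big(nI_\varepsilon\E W_0^{-2}\big)^{1/2}.
\]
So $0$ is regular, and $I<\infty$ by Corollary~\ref{cor.loc}.
\end{proof}

\end{document}
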